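\documentclass[11pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathfrak{D}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\N}{\mathfrak{N}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\eop}{\hfill $\Box$\vspace{1ex}}

\begin{document}

\title{Steady viscous flow past a rotating body: every solution vanishing at infinity is physically reasonable.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The stationary Navier--Stokes system around a translating and rotating body is studied in three dimensions. We prove that every solution whose velocity tends to zero at infinity has a finite Dirichlet integral. No decay rate, integrability or symmetry is assumed, the data may be large, and the pressure is unrestricted. Hence the wake estimates and the asymptotic expansion known for Leray solutions hold for all solutions of the problem. It even suffices that the velocity stays below a fixed threshold near infinity, in which case it converges to a constant vector. We deduce uniqueness of small flows among all solutions vanishing at infinity, and a Liouville theorem for the classical Navier--Stokes system which covers axisymmetric flows with arbitrary bounded swirl.
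\end{abstract}

\section{Introduction}

Let $\D\subset\R^3$ be open and bounded. We think of $\D$ as a rigid body that travels along the $x_1$-axis through a viscous incompressible liquid and spins about this axis, both at a constant rate. If the motion appears steady to an observer on the body, the velocity $u$ and the pressure $p$ satisfy
\begin{equation}\label{ns}
-\Delta u+\tau\,\partial_1u+(u\cdot\nabla)u-(\omega\times x)\cdot\nabla u+\omega\times u+\nabla p=f,\qquad \dv u=0
\end{equation}
in $\overline{\D}^c:=\R^3\setminus\overline{\D}$, together with
\begin{equation}\label{inf}
u(x)\to0\quad\mbox{for}\;\;|x|\to\infty .
\end{equation}
Here $\tau>0$ measures the speed of the body, $\omega=\varrho\,e_1$ with $\varrho\neq0$ is its angular velocity, and the force $f$ has bounded support. Boundary conditions on $\partial\D$ will matter only in our uniqueness result.

The basic problem is to describe $u$ far from the body. For $\varrho=0$, Finn \cite{Finn1}, \cite{Finn2} showed that a solution with $u(x)=O(|x|^{-\gamma})$ for some $\gamma>1/2$ has a paraboloidal wake, and he called such solutions physically reasonable. Babenko \cite{Ba} proved that ``Leray solutions'', that is, solutions with $u\in L^6$ and $\nabla u\in L^2$, belong to this class. For $\varrho\ne0$ the corresponding theorem is due to Galdi and Kyed \cite{GK}; see also \cite{DKN1}. Thus a Leray solution satisfies
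\begin{equation}\label{wake}
|u(x)|\le C\,\bigl(|x|\,s(x)\bigr)^{-1},\qquad |\nabla u(x)|\le C\,\bigl(|x|\,s(x)\bigr)^{-3/2}
\end{equation}
for large $|x|$, where $s(x):=1+|x|-x_1$. Kyed \cite{Ky} identified its leading term. Deuring, Kra\v cmar and Ne\v casov\'a \cite{DKN2} obtained the pointwise expansion
\begin{equation}\label{exp}
u_j(x)=\beta\,E_{j1}(x)+\mathfrak F\,x_j\,(4\pi|x|^3)^{-1}+\mathfrak G_j(x),
\end{equation}
where $E$ is the Oseen tensor, $\mathfrak F$ is the flux, and $\mathfrak G$ is of lower order (Theorem \ref{known} below).

All these results start from a quantitative hypothesis at infinity, which is not part of the problem (\ref{ns}), (\ref{inf}). They leave open whether the problem has further solutions, which decay slowly and dissipate energy at an infinite rate. Perturbation theory does not reach such solutions. If $u=O(|x|^{-\gamma})$ with $\gamma>1/4$ small, convolving $u\otimes u$ with $\nabla E$ returns $O(|x|^{1/2-2\gamma})$, which is an improvement only for $\gamma>1/2$. At slower decay, the velocity across the stream may carry the liquid much farther than diffusion does, so the Oseen system is no longer an approximation to (\ref{ns}).

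We show that no such solutions exist: \emph{every solution of (\ref{ns}), (\ref{inf}) is a Leray solution near infinity, and therefore satisfies (\ref{wake}) and (\ref{exp})}. In fact (\ref{inf}) may be weakened to
\[
\limsup_{|x|\to\infty}|u(x)|\le\epsilon_0(\tau,\varrho),
\]
and then the existence of a limit at infinity is part of the conclusion (Theorem \ref{main}, Corollary \ref{cor1}). As a consequence, the flow produced by small data is unique among all solutions vanishing at infinity (Corollary \ref{cor2}).

The rotational terms in (\ref{ns}) vanish on axisymmetric fields, so our results also apply to axisymmetric solutions of the classical Navier--Stokes system. For these, only the meridional velocity has to stay near a nonzero constant at infinity, and the swirl $u_\phi$ may be any bounded function (Theorem \ref{axi}). An entire solution of this kind is constant (Corollary \ref{cor3}). This is a case of the open Liouville problem for bounded flows with swirl. Koch, Nadirashvili, Seregin and \v Sver\'ak \cite{KNSS} treated flows without swirl and flows with $|u|\le C/r$, where $r$ is the distance to the axis. The theorems in \cite{LZ} and \cite{LRZ} require, among other things, that $r\,u_\phi$ be bounded, and recent work on steady flows such as \cite{WY} assumes a finite Dirichlet integral. We know of no earlier result that covers Corollary \ref{cor3}.

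The proof has two parts. In Section 4 we show that rotation makes the far field axisymmetric up to an error $O(|x|^{-3})$, however slowly $u$ decays. The underlying cancellation in the linear problem is known; see \cite{FH}, \cite{EK} and \cite[Theorem 5.1]{DKN2}. In Sections 5 and 6 we treat the axisymmetric part. As in \cite{HL} and \cite{KNSS}, its swirl and its azimuthal vorticity are described by scalar equations in $\R^5$. The drift in these equations is not a perturbation of the Oseen drift. It becomes one if the stream function is used as a coordinate, as in von Mises' treatment of boundary layers \cite{vM}. We then prove a coercivity estimate for two weights which are constant in shape across the streamlines and are obtained from each other by reflection and inversion. One gives uniqueness among non-decaying solutions, and the other gives existence of a rapidly decaying solution. The estimate uses the positivity method of Agmon \cite{Ag} and anisotropic weights of the type introduced by Farwig \cite{Fa}.

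Two cases remain open. We have no result for non-symmetric flows if $\varrho=0$. If $\tau=0$, we prove the asymptotic axial symmetry (Theorem \ref{sym}), but no decay rate for the axisymmetric part.

\section{Notation. Auxiliary results.}

We write $B_R$ for the open ball of radius $R$ about the origin and $B_R^c$ for its complement. The letter $C$ denotes positive constants which may change from line to line. We fix a smooth radial function $\chi$ with $0\le\chi\le1$, $\chi=0$ on $B_1$ and $\chi=1$ on $B_2^c$, and we put $\chi_R(x):=\chi(x/R)$. The same notation is used in $\R^5$. Cylindrical coordinates about the $x_1$-axis are denoted by $(x_1,r,\phi)$, and the corresponding components of a vector field by $u_1,u_r,u_\phi$.

By a \emph{solution in $B_S^c$} we mean a pair $(u,p)$, smooth on the closed set $B_S^c$, which satisfies (\ref{ns}) there with $f=0$. By interior regularity \cite[Chapters IX and XI]{Ga}, every weak solution of (\ref{ns}) with $u\in W^{1,2}_{loc}$ is a solution in $B_S^c$ for large $S$.

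Let $\varrho\ne0$, let $Q(t)$ be the rotation about $e_1$ by the angle $\varrho t$, and put $\mathcal T:=2\pi/|\varrho|$. If $(u,p)$ is a solution in $B_S^c$, then
\begin{equation}\label{frame}
v(x,t):=Q(t)\,u(Q(t)^Tx),\qquad q(x,t):=p(Q(t)^Tx)
\end{equation}
are $\mathcal T$-periodic in $t$ and satisfy
\begin{equation}\label{per}
\partial_tv-\Delta v+\tau\,\partial_1v+\dv(v\otimes v)+\nabla q=0,\qquad\dv v=0\qquad\mbox{in }B_S^c\times\R .
\end{equation}
For a $\mathcal T$-periodic function $F$, let $\overline F$ be its time average and $F^\circ:=F-\overline F$. We also put $\overline u:=\overline v$ and $u^\circ:=u-\overline u$. The field $u$ is called axisymmetric if $u=\overline u$. In that case $v=u$, and the rotational terms in (\ref{ns}) cancel.

Constants may be subtracted from a solution. Given $c\in\R^3$, choose $x_0$ with $\omega\times x_0=(0,c_2,c_3)$. Then
\begin{equation}\label{shift}
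\widehat u(x):=u(x+x_0)-c,\qquad \widehat p(x):=p(x+x_0)+(\omega\times c)\cdot x
\end{equation}
is a solution near infinity, with $\tau$ replaced by $\tau+c_1$.

We now recall the theory of Leray solutions. In \cite{DKN1} and \cite{DKN2} the velocity is normalized differently, by a factor $\tau$. The first column of the Oseen tensor is
\[
E_{j1}:=(\delta_{j1}\Delta-\partial_j\partial_1)\Phi,\qquad
\Phi(x):=\frac1{4\pi\tau}\int_0^{\tau(|x|-x_1)/2}\frac{1-e^{-t}}t\,dt .
\]

\begin{theorem}[\mbox{\cite{GK}, \cite{DKN1}, \cite[Corollary 3.1]{DKN2}}]\label{known}
Let $\tau>0$, $\varrho\neq0$, and let $(u,p)$ be a solution in $B_S^c$ with $u\in L^6(B_S^c)^3$ and $\nabla u\in L^2(B_S^c)^9$. Put $\mathfrak F:=\int_{\partial B_S}u\cdot x/|x|\,do_x$. Then there is $\beta\in\R$ such that (\ref{wake}) and (\ref{exp}) hold for large $|x|$, with
\[
|\partial^\alpha\mathfrak G(x)|\le C\,\bigl(|x|\,s(x)\bigr)^{-3/2-|\alpha|/2}\ln(2+|x|)\quad\mbox{for}\;\;|\alpha|\le1 .
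\]
\end{theorem}

Let $K(x,t):=(4\pi t)^{-3/2}e^{-|x|^2/(4t)}$ and $N(x):=(4\pi|x|)^{-1}$. The fundamental tensor of the time-dependent Stokes system is $T_{jk}:=\delta_{jk}K+\partial_j\partial_k(N*K)$. It is symmetric and its columns are solenoidal.

\begin{lemma}[\cite{So}]\label{sol}
$|\partial_t^l\partial_x^\alpha T(x,t)|\le C(\alpha,l)\,(|x|^2+t)^{-3/2-|\alpha|/2-l}$ for $x\in\R^3$, $t>0$.
\end{lemma}

The next lemma goes back to Serrin \cite{Se}. We indicate the proof, since it is important that the pressure does not enter.

\begin{lemma}\label{reg}
Let $\tau\ge0$, $\varrho\ne0$, and let $(u,p)$ be a solution in $B_S^c$ with $u$ bounded. Then every derivative of $u$ is bounded in $B_S^c$.
\end{lemma}
\pf Take $v$ from (\ref{frame}). Then $(\partial_t-\Delta)\curl v=\curl\dv G$, where $G$ is a quadratic polynomial in $v$. We work in concentric parabolic cylinders of size at most one, centred at an arbitrary point with $|x|>S+1$. All bounds will be independent of this point.

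Suppose that $v$ is bounded in $L^\infty_tC^\beta_x$ on one such cylinder, where $\beta=0$ to begin with. Let $v_1$ be the heat potential of $\dv(\zeta G)$, with $\zeta$ a cut-off function for this cylinder. Then $v_1$ is bounded in $L^\infty_tC_x^{\beta+\gamma}$ for $\gamma:=2^{-1/2}$. (This choice avoids integer exponents.) Where $\zeta=1$, the function $\curl(v-v_1)$ solves the heat equation and is the curl of a bounded field. So all its derivatives are bounded on a smaller cylinder. Since
\[
-\Delta v=\curl\curl v_1+\curl\curl(v-v_1),
\]
the interior Schauder estimates, applied at fixed time, bound $v$ in $L^\infty_tC_x^{\beta+\gamma}$ on a still smaller cylinder. The lemma follows by iteration. \eop

\begin{lemma}\label{curl}
Let $u$ be smooth and solenoidal in $B_S^c$. Suppose that $u$ and $\nabla u$ are bounded and $\curl u\in L^2(B_S^c)^3$. Then there is $c\in\R^3$ such that
\begin{equation}\label{leray}
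u-c\in L^6(B_S^c)^3,\qquad\nabla u\in L^2(B_S^c)^9,\qquad u(x)\to c\;\;\mbox{for}\;\;|x|\to\infty .
\end{equation}
\end{lemma}
\pf The divergence and the curl of $\chi_Su$ belong to $L^2(\R^3)$. By Plancherel's theorem and Sobolev's inequality, there is $w\in L^6(\R^3)^3$ with $\nabla w\in L^2(\R^3)^9$ which has the same divergence and curl. The field $\chi_Su-w$ is harmonic and lies in $L^\infty+L^6$, so it is a constant $c$. Finally, $w$ is Lipschitz continuous and belongs to $L^6$, so it tends to zero at infinity. \eop

\section{Statement of the main results.}

\begin{theorem}\label{main}
Let $\tau>0$ and $\varrho\ne0$. There is a number $\epsilon_0\in(0,\tau)$, depending only on $\tau$ and $\varrho$, with the following property. If $S>0$ and $(u,p)$ is a solution in $B_S^c$ with
\[
\limsup_{|x|\to\infty}|u(x)|\le\epsilon_0,
\]
then (\ref{leray}) holds for some $c\in\R^3$.
\end{theorem}

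The hypothesis concerns only the behaviour at infinity, so the flow may be arbitrarily large on bounded sets. If (\ref{inf}) is assumed, then $c=0$, and Theorem \ref{known} immediately gives

\begin{corollary}\label{cor1}
Let $\tau>0$, $\varrho\ne0$, and let $(u,p)$ be a solution in $B_S^c$ satisfying (\ref{inf}). Then $u\in L^6(B_S^c)^3$, $\nabla u\in L^2(B_S^c)^9$, and all the conclusions of Theorem \ref{known} hold.
\end{corollary}

For axisymmetric flows the threshold is a universal fraction of the speed $\tau$, and it does not concern the swirl.

\begin{theorem}\label{axi}
There is an absolute constant $\epsilon_*\in(0,1)$ with the following property. Let $\tau>0$, and let $(u,p)$ be a solution in $B_S^c$, with $u$ axisymmetric and bounded. If
\begin{equation}\label{mer}
\limsup_{|x|\to\infty}\,(u_1^2+u_r^2)^{1/2}\le\epsilon_*\,\tau,
\end{equation}
then (\ref{leray}) holds for some $c$ parallel to $e_1$.
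\end{theorem}

\begin{corollary}\label{cor2}
Let $\tau>0$ and $\varrho\ne0$. Let $\D$ be empty or have a Lipschitz boundary, and let $f\in L^2(\overline\D^c)^3$ have bounded support. Let $(u,p)$ and $(u^*,p^*)$ be weak solutions of (\ref{ns}) which satisfy (\ref{inf}) and belong to $W^{1,2}(B_R\setminus\overline\D)^3\times L^2(B_R\setminus\overline\D)$ for every large $R$. If $u=u^*$ on $\partial\D$ and
\[
\operatorname{ess\,sup}\,|x|\,|u^*(x)|<1/2,
\]
then $u=u^*$.
\end{corollary}

A solution $u^*$ with this bound exists, for example, if $\D$ is smooth, $f=0$, the liquid adheres to the body, and $\tau$ and $|\varrho|$ are small \cite{GS}.

\begin{corollary}\label{cor3}
Let $\tau>0$.

(a) Let $\varrho\ne0$. Every smooth solution of (\ref{ns}) in $\R^3$ with $f=0$ and $\limsup_{|x|\to\infty}|u(x)|\le\epsilon_0$ has constant velocity.

(b) Let $w$ be a smooth, bounded, axisymmetric solution of $-\Delta w+(w\cdot\nabla)w+\nabla p=0$, $\dv w=0$ in $\R^3$. If
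\[
\limsup_{|x|\to\infty}\bigl((w_1-\tau)^2+w_r^2\bigr)^{1/2}\le\epsilon_*\,\tau,
\]
then $w$ is constant.
\end{corollary}

\section{The non-axisymmetric part of the velocity.}

In this section $\tau\ge0$ and $\varrho\neq0$. Let $\mathcal P$ be the set of smooth bounded functions on $\R^3\times\R$ which are $\mathcal T$-periodic in $t$ and have time average zero. For $F\in\mathcal P$ put $[F](x):=\sup_t|F(x,t)|$. Define
\[
k_0(x):=|x|^{-1}(1+|x|)^{-2},\qquad k_1(x):=|x|^{-2}(1+|x|)^{-2}.
\]
The kernel bounds in the following lemma correspond to those in \cite{EK}. We need them for solutions that are merely bounded.

\begin{lemma}\label{rep}
Let $z,g\in\mathcal P^3$ and $G\in\mathcal P^{3\times3}$, where $[g]$ has bounded support. Suppose that
\[
\partial_tz-\Delta z+\tau\,\partial_1z+\nabla q=g+\dv G,\qquad\dv z=0\qquad\mbox{in }\R^3\times\R
\]
for some smooth $q$. Suppose also that, along some sequence $R_n\to\infty$, the mean value of $z(\cdot,t)$ over $B_{R_n}$ tends to zero for each $t$. Then
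\[
[z]\le C\,\bigl(k_0*[g]+k_1*[G]\bigr),
\]
where $C$ depends only on $\tau$ and $\varrho$.
\end{lemma}
\pf Put $H(x,\sigma):=T(x-\tau\sigma e_1,\sigma)$. We have
\[
|x-\tau\sigma e_1|^2+\sigma\ge C^{-1}(|x|^2+\sigma)\;\;\mbox{if }\sigma\le2,\qquad
|x-\tau\sigma e_1|^2+\sigma\ge C^{-1}(1+|x|+\sigma)\;\;\mbox{if }\sigma\ge1 .
\]
For the second inequality, distinguish the cases $|x|\ge2\tau\sigma$ and $|x|<2\tau\sigma$. Choose $\kappa\in C^\infty(\R)$ with $\kappa=1$ on $(-\infty,1]$ and $\kappa=0$ on $[2,\infty)$. By Lemma \ref{sol},
\[
|\partial_\sigma^6\partial_x^\alpha H|\le C\,(1+|x|+\sigma)^{-(9+|\alpha|)/2}\quad\mbox{for}\;\;\sigma\ge2 .
\]
On $(0,2]$ we use the same lemma with the first inequality above. It follows that for $|\alpha|\le1$,
\begin{equation}\label{ker}
\int_0^2|\kappa\,\partial_x^\alpha H|(x,\sigma)\,d\sigma+\int_1^\infty\bigl|\partial_\sigma^6\bigl((1-\kappa)\,\partial_x^\alpha H\bigr)\bigr|(x,\sigma)\,d\sigma\le C\,k_{|\alpha|}(x).
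\end{equation}

For $F\in\mathcal P$ let $F^{(j)}\in\mathcal P$ be its $j$-th primitive with respect to time. Then $[F^{(j)}]\le\mathcal T^j[F]$. If $k$ is $H$ or $\partial_lH$, define
\[
I(k,F)(t):=\int_0^2(\kappa k)(\sigma)*F(t-\sigma)\,d\sigma+\int_1^\infty\partial_\sigma^6\bigl((1-\kappa)k\bigr)(\sigma)*F^{(6)}(t-\sigma)\,d\sigma ,
\]
where the convolutions are taken in space. Put
\[
z^*:=I(H,g)+\sum_{l=1}^3I(\partial_lH,G_{\cdot\, l}).
\]
This field is bounded and solenoidal, and by (\ref{ker}) it satisfies the asserted estimate. It remains to show that $z=z^*$.

Let $\varphi=\curl\psi$ with $\psi\in C_0^\infty(\R^3)^3$. Since $\dv\varphi=0$,
\[
\varphi_\sigma(y):=\int K(x-y-\tau\sigma e_1,\sigma)\,\varphi(x)\,dx=\int H(x-y,\sigma)\,\varphi(x)\,dx .
\]
This field is the curl of a rapidly decreasing field and solves $\partial_\sigma\varphi_\sigma=\Delta\varphi_\sigma+\tau\partial_1\varphi_\sigma$. Moreover, $\|\partial_\sigma^j\partial^\alpha\varphi_\sigma\|_{L^1}\le C\sigma^{-1/2}$ for all $j$ and $\alpha$, because the curl may be put on the heat kernel. By cutting off its vector potential, we may use $\varphi_\sigma$ as a test function, and the pressure drops out. With $\langle\cdot,\cdot\rangle$ denoting integration over $\R^3$, this gives
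\[
\langle z(t),\varphi\rangle=\langle z(t-L),\varphi_L\rangle+\int_0^L\bigl(\langle g(t-\sigma),\varphi_\sigma\rangle-\langle G(t-\sigma),\nabla\varphi_\sigma\rangle\bigr)\,d\sigma .
\]
Insert $1=\kappa+(1-\kappa)$ in the integral, and integrate the second part six times by parts in $\sigma$. All terms evaluated at $\sigma=L$ are $O(L^{-1/2})$. Letting $L\to\infty$, we obtain $\langle z(t),\varphi\rangle=\langle z^*(t),\varphi\rangle$. So $z(t)-z^*(t)$ is bounded, solenoidal and irrotational. Hence it is constant in $x$.

The mean value of $z^*(t)$ over $B_R$ tends to zero as $R\to\infty$. For $I(H,g)$ this is clear, since this term decays at infinity. The kernels in $I(\partial_lH,\cdot)$ are integrable in $(x,\sigma)$ by (\ref{ker}), and for each $\sigma$ their integral over $\R^3$ vanishes. The convolution of a bounded function with an integrable kernel of integral zero has mean values over $B_R$ which tend to zero. So the claim follows by dominated convergence in $\sigma$. By the hypothesis on $z$, the constant $z(t)-z^*(t)$ vanishes. \eop

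For a field $u$ on $B_S^c$, define the transverse mean value
\[
\mu_R(u):=|B_R|^{-1}\int_{B_R\setminus B_S}(0,u_2,u_3)\,dx .
\]

\begin{theorem}\label{sym}
There is $\epsilon_1=\epsilon_1(\tau,\varrho)>0$ with the following property. Let $(u,p)$ be a solution in $B_S^c$ with $\limsup_{|x|\to\infty}|u(x)|\le\epsilon_1$, and suppose that $\mu_{R_n}(u)\to0$ along some sequence $R_n\to\infty$. Then for $x\in B_S^c$,
\[
|u^\circ(x)|\le C\,|x|^{-3},\qquad|\nabla u^\circ(x)|+|\nabla^2u^\circ(x)|\le C\,|x|^{-5/2}.
\]
\end{theorem}
\pf Choose $R>S$ with $|u|\le2\epsilon_1$ on $B_R^c$, and take $v$ and $q$ from (\ref{frame}). The flux of $v(\cdot,t)$ through $\partial B_R$ does not depend on $t$, so that of $v^\circ(\cdot,t)$ is zero. Hence $\nabla\chi_R\cdot v^\circ(\cdot,t)$ has integral zero. Applying the Bogovskii operator \cite[Section III.3]{Ga} of the annulus $B_{2R}\setminus\overline{B_{R/2}}$, we obtain $b\in\mathcal P^3$, supported in this annulus, with $\dv b=\nabla\chi_R\cdot v^\circ$. (If necessary, we take $\chi=1$ on a neighbourhood of $B_2^c$.) Put
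\[
z:=\chi_Rv^\circ-b,\qquad G:=-\chi_{2R}\,(v\otimes v)^\circ .
\]
By (\ref{per}), $z$ solves the system in Lemma \ref{rep} with pressure $\chi_Rq^\circ$ and with some $g\in\mathcal P^3$ vanishing for $|x|\ge4R$. The mean value of $z(\cdot,t)$ over $B_{R_n}$ equals $Q(t)\mu_{R_n}(u)+O(R_n^{-3})$, so the lemma applies.

On the support of $G$ we have $v^\circ=z$ and
\[
(v\otimes v)^\circ=\overline v\otimes v^\circ+v^\circ\otimes\overline v+(v^\circ\otimes v^\circ)^\circ .
\]
Hence $[G]\le12\,\epsilon_1[z]$. With $w(x):=(1+|x|)^{-3}$, Lemma \ref{rep} yields
\begin{equation}\label{it}
[z]\le C_g\,w+C_1\,\epsilon_1\,k_1*[z],
\end{equation}
where $C_1$ depends only on $\tau$ and $\varrho$.

There is an absolute constant $A$ with $\|k_1\|_{L^1}\le A$ and $k_1*w\le A\,w$. Indeed, the part $|y|\ge|x|/2$ of the integral $\int k_1(x-y)\,w(y)\,dy$ is at most $8\|k_1\|_{L^1}w(x)$, and the remaining part is $O(|x|^{-4}\ln|x|)$ for large $|x|$. Put $\epsilon_1:=(2AC_1)^{-1}$. Iterating (\ref{it}) $n$ times gives
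\[
[z]\le2\,C_g\,w+2^{-n}\sup\,[z].
\]
Letting $n\to\infty$, we obtain the estimate of $u^\circ=v^\circ(\cdot,0)$.

By Lemma \ref{reg}, the derivatives of $u^\circ$ up to order twelve are bounded. Interpolation on balls of radius one gives $|\nabla^ju^\circ|\le C|x|^{-3(1-j/12)}$ for $j=1,2$. \eop

The exponent $3$ cannot be improved, since $\nabla(x_2|x|^{-3})$ is the velocity of a solution in $B_1^c$.

\section{A scalar equation in five dimensions.}

In this section $X=(X_1,y)\in\R\times\R^4$ and $r:=|y|$. Integrals are taken over $\R^5$ unless stated otherwise, and $H^1_c$ is the set of functions in $W^{1,2}(\R^5)$ with compact support. Hardy's inequality in $\R^4$ gives
\begin{equation}\label{hardy}
\int k^2\,r^{-2}\le\int|\nabla k|^2\quad\mbox{for}\;\;k\in H^1_c .
\end{equation}
We put
\[
\N(k)^2:=\int\bigl(|\nabla k|^2+k^2\,r^{-2}+k^2\,|X|^{-1}\bigr).
\]
In the paraboloidal coordinates $\xi:=|X|+X_1$ and $\eta:=|X|-X_1$, define
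\begin{equation}\label{weights}
h_+:=(8+\xi)^{5/4}(8+\eta)^3,\qquad h_-:=(8+\eta)^{-5/4}(8+\xi)^{-3},\qquad\varphi_\pm:=\tfrac12\ln h_\pm .
\end{equation}
Thus $h_-(X_1,y)=1/h_+(-X_1,y)$. Elementary computations give $\xi\eta=r^2$, $\nabla\xi\cdot\nabla\eta=0$ and
\begin{equation}\label{par}
|\nabla\xi|^2=\frac{2\xi}{|X|},\quad|\nabla\eta|^2=\frac{2\eta}{|X|},\quad\Delta\xi=\Delta\eta=\frac4{|X|},\quad\partial_1\xi=\frac\xi{|X|},\quad\partial_1\eta=-\frac\eta{|X|}.
\end{equation}
Moreover, $r\,\partial_r\xi=r\,\partial_r\eta=\xi\eta/|X|$. Consequently
\begin{equation}\label{phi}
|\nabla\varphi_\pm|^2+|\partial_1\varphi_\pm|\le C\,|X|^{-1},\qquad|r\,\partial_r\varphi_\pm|\le C .
\end{equation}
We shall also use that
\begin{equation}\label{size}
1+|X|\le h_+\le C\,(1+|X|)^{17/4},\qquad h_-\le1,\qquad\int h_-\,r^{-2}\,|X|^{-1}<\infty .
\end{equation}
The last relation holds because $r\,dr\,dX_1=\frac12|X|\,d\xi\,d\eta$, so that the integral is a multiple of $\int_0^\infty\int_0^\infty h_-\,d\xi\,d\eta$. The exponent $5/4>1$ in (\ref{weights}) is what makes both the first and the last relation in (\ref{size}) true.

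\begin{lemma}\label{model}
There is $c_0>0$ such that for both signs and all $k\in H^1_c$,
\[
\mathfrak Q_\pm(k):=\int\Bigl(|\nabla k|^2-\bigl(|\nabla\varphi_\pm|^2+\partial_1\varphi_\pm\bigr)\,k^2\Bigr)\ge c_0\,\N(k)^2 .
\]
\end{lemma}
\pf Put $P:=1/h_+$. By (\ref{par}),
\begin{eqnarray*}
|X|\,\frac{-\Delta P+\partial_1P}P&=&\frac{(\xi-4)P_\xi-2\xi P_{\xi\xi}}P+\frac{-(\eta+4)P_\eta-2\eta P_{\eta\eta}}P\\
&=&\Bigl(-\frac54+\frac{15}{8+\xi}-\frac{45\,\xi}{8\,(8+\xi)^2}\Bigr)+\Bigl(\frac{21}{16}+3\Bigl(\frac\eta{8+\eta}-\frac14\Bigr)^2\Bigr)\;\ge\;\frac1{16}.
\end{eqnarray*}
Since $P=e^{-2\varphi_+}$, this means that
\[
\Delta\varphi_+-2|\nabla\varphi_+|^2-\partial_1\varphi_+\ge(32\,|X|)^{-1}.
\]
On the other hand,
\[
0\le\int|\nabla k+k\nabla\varphi_+|^2=\int\bigl(|\nabla k|^2+(|\nabla\varphi_+|^2-\Delta\varphi_+)\,k^2\bigr).
\]
The singularity at the origin is harmless here, because $\varphi_+$ is Lipschitz continuous and its second derivatives are $O(|X|^{-1})$. Combining the last two inequalities, we get
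\[
\mathfrak Q_+(k)\ge\frac1{32}\int k^2|X|^{-1}.
\]
By (\ref{phi}) we also have $\mathfrak Q_+(k)\ge\int|\nabla k|^2-C\int k^2|X|^{-1}$. A convex combination of these bounds, together with (\ref{hardy}), proves the lemma for the upper sign. Since $\varphi_-(X_1,y)=-\varphi_+(-X_1,y)$, we have $\mathfrak Q_-(k)=\mathfrak Q_+(\check k)$ with $\check k(X_1,y):=k(-X_1,y)$. This settles the lower sign. \eop

Now let $m$ be a smooth function on $\R^5$, let $b$ be a smooth vector field, and let $a_1,a_2$ be measurable vector fields. We assume that for some $\delta>0$,
\begin{equation}\label{h1}
|m-1|+r\,|\nabla m|+|b-e_1|+r\,|a_1|+r\,|a_2|\le\delta,
\end{equation}
\begin{equation}\label{h2}
\dv b=0,\qquad b\cdot\nabla(\sqrt m\,y_j)=0\quad(1\le j\le4).
\end{equation}
No decay of $b-e_1$ is required. The second condition in (\ref{h2}) takes its place: it says that the map
\[
\Lambda(X):=(X_1,\sqrt{m(X)}\;y)
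\]
straightens the integral curves of $b$, that is, $(D\Lambda)\,b=b_1e_1$. By (\ref{h1}) we have $|D\Lambda-I|\le C\delta$. So for small $\delta$, $\Lambda$ is a diffeomorphism of $\R^5$. It changes $r$ and $|X|$ by factors $1+O(\delta)$. Define
\[
\B(\theta,\psi):=\int\bigl((m\nabla\theta+\theta\,a_1)\cdot\nabla\psi+\psi\,(b+a_2)\cdot\nabla\theta\bigr)\quad\mbox{for}\;\;\theta\in W^{1,2}_{loc}(\R^5),\;\psi\in H^1_c .
\]
The integral converges by (\ref{hardy}).

\begin{lemma}\label{coer}
There is an absolute constant $\delta_0>0$ such that the following holds if (\ref{h1}) and (\ref{h2}) are satisfied with $\delta\le\delta_0$. Let $\varphi:=\varphi_\pm\circ\Lambda$. Then $|\varphi-\varphi_\pm|\le C$, $|\nabla\varphi|^2\le C|X|^{-1}$, and
\[
\B(e^{-\varphi}k,\,e^\varphi k)\ge\frac{c_0}4\,\N(k)^2\quad\mbox{for}\;\;k\in H^1_c .
\]
\end{lemma}
\pf The first two assertions follow from (\ref{phi}). Since $\int k\,b\cdot\nabla k=0$, we have
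\begin{eqnarray*}
\B(e^{-\varphi}k,e^\varphi k)&=&\int\Bigl(m\,\bigl(|\nabla k|^2-|\nabla\varphi|^2k^2\bigr)-(b\cdot\nabla\varphi)\,k^2\Bigr)\\
&&+\int k\,\bigl(a_1\cdot(\nabla k+k\nabla\varphi)+a_2\cdot(\nabla k-k\nabla\varphi)\bigr).
\end{eqnarray*}
The second integral is bounded in modulus by $C\delta\,\N(k)^2$. In the first one we use $(D\Lambda)b=b_1e_1$ and (\ref{phi}), which give
\[
b\cdot\nabla\varphi=b_1\,(\partial_1\varphi_\pm)\circ\Lambda=(\partial_1\varphi_\pm)\circ\Lambda+O(\delta|X|^{-1}).
\]
Similarly, $|\nabla\varphi|^2=|\nabla\varphi_\pm|^2\circ\Lambda+O(\delta|X|^{-1})$. Put $\widetilde k:=k\circ\Lambda^{-1}$. Changing variables, with Jacobian $1+O(\delta)$, we arrive at
\[
\bigl|\B(e^{-\varphi}k,e^\varphi k)-\mathfrak Q_\pm(\widetilde k)\bigr|\le C\delta\,\N(k)^2,\qquad\N(\widetilde k)^2\ge(1-C\delta)\,\N(k)^2 .
\]
Now apply Lemma \ref{model}. \eop

\begin{theorem}\label{scalar}
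Let (\ref{h1}) and (\ref{h2}) hold with $\delta\le\delta_0$. Let $F$ be a measurable function with
\begin{equation}\label{src}
\int h_+\min\{r^2,|X|\}\,F^2<\infty .
\end{equation}
Suppose that $\theta\in W^{1,2}_{loc}(\R^5)$, that $r\,\theta$ is bounded, and that $\B(\theta,\psi)=\int F\psi$ for all $\psi\in H^1_c$. Then
\begin{equation}\label{gain}
\int h_+\,\bigl(|\nabla\theta|^2+\theta^2\,r^{-2}+\theta^2\,|X|^{-1}\bigr)<\infty .
\end{equation}
\end{theorem}
\pf We first construct a solution which satisfies (\ref{gain}). Take $\varphi:=\varphi_+\circ\Lambda$. The form $(k,l)\mapsto\B(e^{-\varphi}k,e^\varphi l)$ is bounded on $W^{1,2}_0(B_n)$, and it is coercive by Lemma \ref{coer}. By (\ref{src}), $|\int Fe^\varphi l|\le C\,\N(l)$. The Lax--Milgram theorem therefore provides $k_n\in W^{1,2}_0(B_n)$ with
\[
\B(e^{-\varphi}k_n,\psi)=\int F\psi\quad\mbox{for}\;\;\psi\in W^{1,2}_0(B_n),\qquad\N(k_n)\le C,
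\]
where $C$ does not depend on $n$. A subsequence of $e^{-\varphi}k_n$ converges weakly in $W^{1,2}_{loc}$ to a solution $\theta^*$ of the same equation as $\theta$. Since $|\nabla\varphi|^2\le C|X|^{-1}$, this solution satisfies (\ref{gain}).

It remains to show that $d:=\theta-\theta^*$ vanishes. We have $\B(d,\psi)=0$ for $\psi\in H^1_c$. From now on let $\varphi:=\varphi_-\circ\Lambda$. By (\ref{size}), the boundedness of $r\theta$, and (\ref{gain}) for $\theta^*$, the function $e^{2\varphi}d^2|X|^{-1}$ is integrable. Hence
\[
J_n:=\int_{B_{2n}\setminus B_n}e^{2\varphi}\,d^2\,|X|^{-1}\to0\quad\mbox{for}\;\;n\to\infty .
\]
Put $\zeta_n:=1-\chi_n$ and $l_n:=e^\varphi\zeta_nd$. Subtracting the equation $\B(d,e^{2\varphi}\zeta_n^2d)=0$, we find
\[
\B(e^{-\varphi}l_n,e^\varphi l_n)=\int e^{2\varphi}d^2\Bigl(m\,|\nabla\zeta_n|^2+\zeta_n\,(2m\nabla\varphi+b+a_2-a_1)\cdot\nabla\zeta_n\Bigr).
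\]
We have $|\nabla\zeta_n|\le C/n$. So the terms containing $a_1$ and $a_2$ are bounded by $C\,\|l_n/r\|_{L^2}\,J_n^{1/2}$, and the others by $CJ_n$. Lemma \ref{coer} gives
\[
\N(l_n)^2\le C\,J_n+C\,\N(l_n)\,J_n^{1/2}.
\]
Thus $\N(l_n)\to0$, which implies $d=0$. \eop

\section{The axisymmetric part of the velocity.}

\begin{theorem}\label{forced}
There is an absolute constant $\epsilon_*\in(0,1)$ with the following property. Let $\tau>0$, and let $V$ and $F$ be smooth axisymmetric fields in $B_S^c\subset\R^3$ such that, for some smooth $q$,
\begin{equation}\label{mean}
-\Delta V+\tau\,\partial_1V+(V\cdot\nabla)V+\nabla q=F,\qquad\dv V=0 .
\end{equation}
Suppose that $V$ and $\nabla V$ are bounded, that $|F|+|\nabla F|\le C|x|^{-5}$, and that $V$ satisfies (\ref{mer}). Then $\curl V\in L^2(B_S^c)^3$.
\end{theorem}
\pf Replacing $V(x)$ by $\tau^{-1}V(x/\tau)$, we may assume $\tau=1$.

\emph{The scalar equations.} Put
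\[
\Theta:=V_\phi/r,\qquad Z:=(\curl V)_\phi/r .
\]
The functions $V_1$, $V_r/r$, $\Theta$ and $Z$ are smooth and even in $r$. So we may consider them as smooth functions of $X=(x_1,y)\in\R^5$, with $r=|y|$ and $|X|=|x|\ge S$. The measure $r^{-2}dX$ then corresponds to a constant multiple of $dx$. Define the vector field
\[
U:=\bigl(1+V_1,\;(V_r/r)\,y\bigr).
\]
Its divergence in $\R^5$ is $2V_r/r$. The azimuthal components of (\ref{mean}) and of its curl, divided by $r$, read as follows, with all operators acting in $\R^5$:
\begin{equation}\label{swirl}
-\Delta\Theta+\dv(\Theta\,U)=F_\phi/r,
\end{equation}
\begin{equation}\label{vort}
-\Delta Z+U\cdot\nabla Z=\partial_1(\Theta^2)+(\curl F)_\phi/r .
\end{equation}
Both $r\Theta$ and $rZ$ are bounded.

\emph{The drift.} Let $\mathfrak F$ be the flux of $V$ through $\partial B_S$, and put $A(x):=\mathfrak F\,x\,(4\pi|x|^3)^{-1}$. The field $W:=V_1e_1+V_re_r-A$ is solenoidal and has flux zero. Choose $R>S$ so large that
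\[
|W|\le2\epsilon_*\;\;\mbox{on }B_R^c,\qquad|\mathfrak F|\le\epsilon_*R .
\]
Let $2\pi\Psi(x)$ be the outward flux of $W$ through the spherical cap $\{x':|x'|=|x|,\;x_1'>x_1\}$. Then $\partial_r\Psi=rW_1$ and $\partial_1\Psi=-rW_r$. Up to sign, $2\pi\Psi(x)$ is also the flux through the complementary cap. The smaller of the two caps has area at most $2\pi r^2$. Hence
\[
|\Psi|\le2\epsilon_*\,r^2,\qquad|\nabla\Psi|\le2\epsilon_*\,r\qquad\mbox{on }B_R^c .
\]
Near either half of the axis we have $\Psi/r^2=\int_0^1t\,W_1(x_1,tr)\,dt$, so $\Psi/r^2$ is smooth as a function of $X$. Define on all of $\R^5$
\[
m:=1+2\chi_R\,\Psi/r^2,\qquad U_0:=\bigl(m+\tfrac12\,y\cdot\nabla_ym,\;-\tfrac12\,(\partial_1m)\,y\bigr),
\]
\[
b:=m\,U_0,\qquad a:=\chi_R\,\mathfrak F\,X\,(4\pi|X|^3)^{-1}.
\]
By construction, $U=U_0+a$ for $|X|\ge2R$, and
\begin{equation}\label{small}
|m-1|+r\,|\nabla m|+|b-e_1|+r\,|a|\le C\,\epsilon_*
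\end{equation}
with an absolute constant $C$. Direct differentiation gives
\[
U_0\cdot\nabla m=m\,\partial_1m,\qquad\dv U_0=-\partial_1m .
\]
Therefore $\dv b=0$ and
\[
U_0\cdot\nabla(\sqrt m\,y_j)=\tfrac12\sqrt m\,(\partial_1m)\,y_j-\tfrac12\sqrt m\,(\partial_1m)\,y_j=0,
\]
which is (\ref{h2}). In view of (\ref{small}), we may fix $\epsilon_*$ so that (\ref{h1}) holds with $\delta=\delta_0$ for both choices of $a_1,a_2$ made below.

\emph{The swirl.} Put $\theta:=\chi_{2R}\Theta/m$. By (\ref{swirl}),
\[
-\dv\bigl(m\nabla\theta+\theta\,(\nabla m-m\,a)\bigr)+b\cdot\nabla\theta=\chi_{2R}\,F_\phi/r+g_1\quad\mbox{in }\R^5,
\]
where $g_1\in C_0^\infty(\R^5)$. This is the equation of Theorem \ref{scalar} with $a_1=\nabla m-ma$ and $a_2=0$. Condition (\ref{src}) holds, since by (\ref{size})
\begin{equation}\label{force}
\int_{|X|>R}h_+\,|X|\,|X|^{-10}\,r^{-2}\,dX\le C\int_{|x|>R}|x|^{-19/4}\,dx<\infty .
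\end{equation}
So $\theta$ satisfies (\ref{gain}). As $|\nabla m|\le C/r$, it follows that
\begin{equation}\label{Theta}
\int_{|X|>2R}h_+\,\bigl(|\nabla\Theta|^2+\Theta^2\,r^{-2}\bigr)\,dX<\infty .
\end{equation}

\emph{The azimuthal vorticity.} Now put $\theta:=\chi_{2R}Z$. Multiplying (\ref{vort}) by $m\chi_{2R}$, we get
\[
-\dv(m\nabla\theta)+(b+\nabla m+m\,a)\cdot\nabla\theta=m\,\chi_{2R}\,\bigl(2\,\Theta\,\partial_1\Theta+(\curl F)_\phi/r\bigr)+g_2,
\]
where $g_2\in C_0^\infty(\R^5)$. This is the equation of Theorem \ref{scalar} with $a_1=0$ and $a_2=\nabla m+ma$. The term containing $F$ satisfies (\ref{src}) by (\ref{force}). The term containing $\Theta$ satisfies it by (\ref{Theta}), because $r^2\,|\Theta\,\partial_1\Theta|^2\le C|\nabla\Theta|^2$. So (\ref{gain}) holds again, and since $h_+\ge|X|$,
\begin{equation}\label{Z}
\int_{|X|>4R}Z^2\,dX<\infty .
\end{equation}

Finally,
\[
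\curl V=(2\Theta+r\,\partial_r\Theta)\,e_1-r\,\partial_1\Theta\,e_r+r\,Z\,e_\phi .
\]
Hence
\[
\int_{|x|>4R}|\curl V|^2\,dx\le C\int_{|X|>4R}\bigl(\Theta^2r^{-2}+|\nabla\Theta|^2+Z^2\bigr)\,dX ,
\]
and this is finite by (\ref{Theta}) and (\ref{Z}). \eop

\section{Proof of Theorems \ref{main} and \ref{axi} and of Corollaries \ref{cor2} and \ref{cor3}.}

\noindent{\bf Proof of Theorem \ref{main}:}
Put $\epsilon_0:=\frac12\min\{\epsilon_1,\epsilon_*\tau\}$, with $\epsilon_1$ from Theorem \ref{sym} and $\epsilon_*$ from Theorem \ref{forced}. Along some sequence $R_n\to\infty$, the vectors $\mu_{R_n}(u)$ converge to a vector $c'$ orthogonal to $e_1$, with $|c'|\le\epsilon_0$. Apply the transformation (\ref{shift}) with $c=c'$. It leaves $\tau$ unchanged, and a translation changes $\mu_R$ only by $O(1/R)$. So we may assume from the outset that
\[
\limsup_{|x|\to\infty}|u(x)|\le2\epsilon_0,\qquad\mu_{R_n}(u)\to0 .
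\]
Then Theorem \ref{sym} applies. Averaging (\ref{per}) in time shows that $V:=\overline u$ solves (\ref{mean}) with
\[
F:=-\overline{(v^\circ\cdot\nabla)\,v^\circ}.
\]
This field is axisymmetric, and $|F|+|\nabla F|\le C|x|^{-5}$ by Theorem \ref{sym}. By Lemma \ref{reg}, $V$ and $\nabla V$ are bounded. Moreover, $\limsup|V|\le2\epsilon_0\le\epsilon_*\tau$. Theorem \ref{forced} yields $\curl\overline u\in L^2(B_S^c)^3$, and Theorem \ref{sym} yields $\curl u^\circ\in L^2(B_S^c)^3$. Now Lemma \ref{curl} gives (\ref{leray}). \eop

\noindent{\bf Proof of Theorem \ref{axi}:}
Since $u$ is axisymmetric, it solves (\ref{ns}) for every $\varrho$, so Lemma \ref{reg} is available. Apply Theorem \ref{forced} with $F=0$, and then Lemma \ref{curl}. The limit of an axisymmetric field is parallel to $e_1$. \eop

\noindent{\bf Proof of Corollary \ref{cor2}:}
By Corollary \ref{cor1}, both solutions satisfy (\ref{wake}). In particular they belong to $L^4(B_S^c)^3$ for large $S$, and their $L^2$-norms on $A_R:=B_{2R}\setminus B_R$ are bounded uniformly in $R\ge S$.

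We first consider the pressure. The rotational terms in (\ref{ns}) are solenoidal, so $-\Delta p=\sum_{j,k}\partial_j\partial_k(u_ju_k)$ in $B_S^c$. Hence $p=p_0+h$, where $h$ is harmonic for $|x|>S$, and $p_0\in L^2(\R^3)$ is obtained by applying Riesz transforms to the restriction of $u\otimes u$ to $B_S^c$. For large $|x|$, integrate (\ref{ns}) against a mollifier of radius $|x|/2$ which is radial about $x$, and move all derivatives of $u$ and $p_0$ onto the mollifier. The mean value property and (\ref{inf}) show that $\nabla h(x)\to0$ for $|x|\to\infty$. So $h=\mbox{const}+O(|x|^{-1})$. The same holds for $p^*$. After adjusting a constant, $q:=p-p^*$ therefore satisfies $\|q\|_{L^2(A_R)}\le CR^{1/2}$.

Put $w:=u-u^*$ and $\zeta_R:=1-\chi_R$. Test the difference of the two equations with $\zeta_Rw$. The rotational terms drop out, because $\zeta_R$ is radial. We obtain
\begin{eqnarray*}
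\int\zeta_R\,|\nabla w|^2\,dx&=&\int\zeta_R\,\bigl((w\cdot\nabla)w\bigr)\cdot u^*\,dx+\int_{A_R}\tfrac12\,|w|^2\,\bigl(\Delta\zeta_R+(\tau e_1+u)\cdot\nabla\zeta_R\bigr)\,dx\\
&&+\int_{A_R}(q+w\cdot u^*)\,w\cdot\nabla\zeta_R\,dx .
\end{eqnarray*}
The integrals over $A_R$ are $O(R^{-1/2})$. Let $R\to\infty$ and apply Hardy's inequality to the zero extension of $w$. This gives
\[
\|\nabla w\|_{L^2}^2\le2\,\bigl(\operatorname{ess\,sup}|x|\,|u^*|\bigr)\,\|\nabla w\|_{L^2}^2 .
\]
Hence $\nabla w=0$, and so $w=0$. \eop

\noindent{\bf Proof of Corollary \ref{cor3}:}
In case (a), Theorem \ref{main} shows that $u$ has a limit $c$, with $|c|\le\epsilon_0<\tau$. In case (b), the field $u:=w-\tau e_1$ solves (\ref{ns}) with $\varrho=1$ and $f=0$. By Theorem \ref{axi} it has a limit $c=c_1e_1$, with $|c_1|\le\epsilon_*\tau<\tau$. In both cases, the field $\widehat u$ from (\ref{shift}) is a solution in $\R^3$ with parameter $\tau+c_1>0$, and it vanishes at infinity. Corollary \ref{cor2}, with $\D=\emptyset$ and $u^*=0$, gives $\widehat u=0$. \eop

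\end{document}
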